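\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1.1in]{geometry}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{question}[subsection]{Question}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\del}{\partial}
\newcommand{\haus}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\sing}{\mathrm{sing}\,}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\mindex}{\mathrm{index}}

\title[Topology of minimal hypersurfaces]{Topology of minimal hypersurfaces with bounded area and index in dimensions eight and nine}
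\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Edelen proved that minimal hypersurfaces of bounded area and index in a closed $8$-manifold have finitely many diffeomorphism types. We show that in ambient dimension at most $8$, those of bounded area and index at most $I$ form at most $C^{1+I}$ isotopy classes and have total Betti number at most $C(1+I)$. The latter rate is optimal. We also show that $8$ is the last dimension in which finiteness holds. In every higher dimension there is a closed manifold, with one fixed smooth metric, containing smooth stable minimal hypersurfaces of bounded area and unbounded fourth Betti number. With bounded index in place of stability, this happens on every closed manifold of dimension at least $9$, and on $S^9$ for metrics arbitrarily close to the round one.
\end{abstract}

\maketitle

\section{Introduction}

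This paper concerns the amount of topology that an embedded minimal hypersurface $M^n \subset (N^{n+1},g)$ of bounded area can carry, as a function of its Morse index and of the dimension.

For $n+1 \leq 7$, bounds on area and index leave only finitely many diffeomorphism types \cite{CKM}, \cite{BuSh}. When $n+1 = 8$, a sequence of smooth hypersurfaces can converge to a singular one, even if all of them are stable. Edelen \cite{Ede} described these degenerations and deduced that finiteness still holds: there are at most $K(N,g,I,\Lambda)$ diffeomorphism types with area at most $\Lambda$ and index at most $I$, and at most that many bi-Lipschitz types if isolated singularities are allowed. The proof is a contradiction argument combined with induction on $I$, and it gives no estimate for $K$.

\begin{question}\label{q:main}
How does the topology of $M$ grow with its index? Does finiteness persist when $n+1 \geq 9$?
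\end{question}

Our answer is the following. Section \ref{sec:thm} has more precise statements.

\begin{theorem}\label{thm:intro}
Let $(N,g)$ be a closed $8$-manifold with a $C^3$ metric, and let $\Lambda > 0$. There is a $C(N,g,\Lambda)$ so that, for every $I$, the closed embedded minimal hypersurfaces with area at most $\Lambda$ and index at most $I$ form at most $C^{1+I}$ ambient isotopy classes, and each has total Betti number at most $C(1+I)$.

In every dimension $n+1 \geq 9$ there is a closed manifold with a $C^\infty$ metric containing smooth, closed, connected, embedded, stable minimal hypersurfaces of bounded area and of infinitely many homotopy types.
\end{theorem}

The closest quantitative result is due to Song \cite{Song}. He bounded the total Betti number by $C(1+I)$ when $n+1 \leq 7$, and bounded the size of the singular set when $n+1 \geq 8$. He conjectured that the Betti number bound has counterexamples in the latter range. Theorem \ref{thm:intro} shows that there are none in dimension $8$, and that there are some in every higher dimension. Song's estimates were extended to prescribed mean curvature in \cite{AMM}, where the Betti number bound again stops at dimension $7$. For surfaces in $3$-manifolds, Caniato \cite{Can} has obtained a bound that is additive in area and index. To our knowledge the exponential count of isotopy classes is new in every dimension.

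It is known that minimal hypersurfaces can behave badly near the cylinder $\bC^{3,3} \times \R \subset \R^9$ over the Simons cone. Simon \cite{Sim23} constructed stable examples, in smooth metrics, whose singular set is an arbitrary closed subset of the axis. Liu \cite{Liu} showed that these are area-minimizing. Further examples near cylindrical cones appear in \cite{Sze}, \cite{HaSp}. Those works concern the singular set of a single hypersurface, and we do not use them. Our problem is to make infinitely many smooth closed hypersurfaces, which accumulate on one another, minimal for the same smooth metric.

Several questions remain. We do not know whether the exponential rate $C^{1+I}$ is attained, and our dependence on $\Lambda$ is not effective. Our stable closed examples are one-sided, while our two-sided closed examples are only shown to have bounded index. The metrics in the closed examples are not real-analytic, although the local version of the counterexample exists in Euclidean space.

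\section{Main theorems}\label{sec:thm}

Let $N^{n+1}$ be a closed manifold with a fixed smooth metric $h$. For an embedded hypersurface $M$ we put $\sing M = \overline M \setminus M$, assuming that removable singular points have been added to $M$. We do not require $M$ to be connected or two-sided. The index is computed on compactly supported sections of the normal bundle, and stable means index zero.

For $2 \leq n \leq 7$, let $\cM(\Lambda,I)$ be the set of $C^2$ embedded hypersurfaces $M \subset N$ with $\sing M$ finite (and empty if $n \leq 6$) which are minimal for some $C^3$ metric $g$ satisfying
\[
g \geq \Lambda^{-1}h, \qquad |g|_{C^3(N,h)} \leq \Lambda, \qquad \haus^n_g(M) \leq \Lambda, \qquad \mindex(M,g) \leq I .
\]
Call $M$ and $M'$ \emph{equivalent} if there is a bi-Lipschitz homeomorphism of $N$, isotopic to the identity, which takes $M$ to $M'$ and restricts to a $C^1$ diffeomorphism $N \setminus \sing M \to N \setminus \sing M'$. For closed hypersurfaces we require the isotopy to be through diffeomorphisms.

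\begin{theorem}\label{thm:main1}
Let $2 \leq n \leq 7$. There is a $C(N,h,\Lambda)$ so that the following hold for every $I \geq 0$.
\begin{enumerate}
\item $\cM(\Lambda,I)$ has at most $C^{1+I}$ equivalence classes.
\item If $M \in \cM(\Lambda,I)$, then $M$ and $\overline M$ have total Betti number at most $C(1+I)$ over every field. If $M$ is closed, it carries a Riemannian metric with $|\sec| \leq 1$, injectivity radius at least $1$, and volume at most $C(1+I)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The linear rate in (2) cannot be improved; see Section \ref{sec:sharp}. Unlike \cite[Theorem 2.4]{Ede}, we make no claim about the Lipschitz constants of the equivalences.
\end{remark}

Above dimension $8$ there is no bound at all.

\begin{theorem}\label{thm:main2}
In each of the following settings there is a $C^\infty$ metric $g$ and a sequence of smooth, closed, connected, embedded $g$-minimal hypersurfaces $M_j$ with bounded area, bounded index, and $b_4(M_j) \to \infty$.
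\begin{enumerate}
\item On $S^9$, with $g$ conformal to the round metric and in any prescribed $C^\infty$ neighborhood of it.
\item On any closed manifold of dimension at least $9$.
\item On some closed manifold of any given dimension at least $9$, with every $M_j$ stable.
\end{enumerate}
\end{theorem}

The local finiteness theorem \cite[Theorem 2.1]{Ede} fails in dimension $9$ even for the flat metric.

\begin{theorem}\label{thm:main3}
There are smooth area-minimizing boundaries $M_j$ in $B_1 \subset \R^9$ which converge to $\bC^{3,3} \times \R$ and satisfy $b_4(M_j \cap B_{1/2}) \to \infty$.
\end{theorem}

\section{Outline of proof}

For Theorem \ref{thm:main1} we first find a set $P$ of $C(1+I)$ points such that $|A| \leq C/\dist(\cdot,P)$. The complement of $P$ then consists of $C(1+I)$ balls on which $M$ has bounded geometry after rescaling, together with $C(1+I)$ long necks. This plan follows Song's \cite{Song}. Our count of scales is a version of the well-separated pair decomposition \cite{CaKo}, and the induction on density that we use in stable regions is of the kind found in \cite{ChNa}, \cite{NaVa}, \cite{Ede}.

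As Edelen observed, the {\L}ojasiewicz--Simon inequality prevents a neck from drifting through a family of cones. We can therefore shorten every neck to a fixed length by an ambient isotopy. The resulting hypersurface is determined up to isotopy by a subtree, with $C(1+I)$ vertices, of a fixed forest of bounded degree, and by a bounded amount of data at each vertex. There are exponentially many such descriptions.

The Simons cone has two smoothings, one on each side \cite{BDG}, \cite{HaSi}. For Theorem \ref{thm:main3} we solve a Plateau problem near $\bC^{3,3} \times S^1$ with small oscillating boundary data. An explicit barrier forces the solution to pass the axis on alternating sides, and every alternation creates homology.

For Theorem \ref{thm:main2} we rotate the hypersurface $\{|x| = |\xi|\} \subset S^9$ so that the singular circle of each copy misses all the other copies. We then insert the local examples near these circles, one copy at a time. The rotation produces a Jacobi field that changes sign, so these examples are unstable. To obtain stability we join its two nodal domains by a handle and stretch the metric in the normal direction.

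\section{Preliminaries}\label{sec:prelim}

In Sections \ref{sec:prelim}--\ref{sec:count} we take $2 \leq n \leq 7$ and $M \in \cM(\Lambda,I)$, with metric $g$. Constants $C,c > 0$ depend only on $(N,h,\Lambda)$ unless we say otherwise. In particular they never depend on $I$. Until Section \ref{sec:count}, balls and the distance $d$ refer to $g$.

Fix a finite atlas of smooth charts, each of which extends to a neighborhood of its closure. Choose $r_* > 0$ so small that every ball of radius $r_*$ lies in a chart, and so that
\[
\theta(x,r) = e^{Cr} r^{-n} \haus^n(M \cap B_r(x))
\]
is nondecreasing in $r \leq r_*$ and bounded by $C$. Let $r_M(x)$ be the supremum of those $r \leq r_*$ for which $B_r(x)$ misses $\sing M$ and $|A| \leq 1/r$ on $M \cap B_r(x)$. By elliptic regularity $M$ is $C^{3,\alpha}$, with scale-invariant estimates on balls $B_{c\,r_M(x)}(x)$.

We use the following known results.

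\emph{Local stability.} $M$ is stable in some ball about each point \cite[Lemma 4.1]{Ede}. At most $I$ disjoint open sets can be unstable.

\emph{Compactness} (\cite{ScSi}; see \cite[Lemma 4.4]{Ede}). Let $g_i$ converge in $C^3$ to the Euclidean metric on an open subset of $\R^{n+1}$. Let $M_i$ be stable $g_i$-minimal hypersurfaces with locally bounded area and singular sets as in Section \ref{sec:thm}. Then a subsequence converges to a stationary integral varifold with discrete singular set. Away from that set the convergence is graphical in $C^3$, possibly with multiplicity.

\emph{The {\L}ojasiewicz--Simon inequality} \cite[Theorem 3]{Sim83}. Let $\Sigma \subset S^n$ be a closed minimal hypersurface. Let $\cE(v)$ and $\cN(v)$ be the area and mean curvature of the normal graph of $v$ over $\Sigma$. There are $\eta > 0$, $\vartheta \in (0,1/2]$ and $C$, depending on $\Sigma$, such that
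\begin{equation}\label{eqn:loj}
|\cE(v) - \cE(0)|^{1-\vartheta} \leq C \|\cN(v)\|_{L^2} \qquad \text{whenever } |v|_{C^3} \leq \eta .
\end{equation}

\emph{Maximum principles.} If the supports of two stationary codimension one varifolds meet in a set of $\haus^{n-2}$-measure zero, they are disjoint \cite{Ilm}. In any dimension, if $E_1 \subset E_2$ are perimeter minimizing and the regular parts of their boundaries are disjoint, then their boundaries are disjoint \cite{Sim87}.

Finally we fix notation for graphs over cones. For each smooth closed connected hypersurface $\Sigma \subset S^n$ choose a unit normal $\nu$, and a number $\tau_\Sigma \in (0,1]$ such that the normal exponential map embeds $\Sigma \times [-4\tau_\Sigma,4\tau_\Sigma]$. Write $C(\Sigma)$ for the cone over $\Sigma$, and put $t = -\log|x|$. The \emph{graph} of a function $v(\omega,t)$, $\omega \in \Sigma$, is the set of points $e^{-t}\exp_\omega(v(\omega,t)\nu(\omega))$. Norms of $v$ are taken in the product metric of $\Sigma \times \R$.

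\section{Concentration points}\label{sec:points}

Fix $L \geq 100$, $\delta > 0$ and $\bar r \leq r_*/L$, and let $P \subset N$ be a finite $\bar r$-dense set. Enumerate $P$ so that each $p_j$ is as far as possible from $\{p_1,\dots,p_{j-1}\}$. Call that distance $R_j$, with $R_1 = \infty$.

A \emph{node} is a pair $(p_j,r)$ with $r \leq \bar r$ a power of $2$ and $r < R_j$. A node $(p,r)$ is \emph{good} if
\begin{equation}\label{eqn:good}
P \cap \{r/L \leq d(\cdot,p) \leq Lr\} = \emptyset \quad \text{and} \quad \lfloor \theta(p,r/L)/\delta \rfloor = \lfloor \theta(p,Lr)/\delta \rfloor ,
\end{equation}
and \emph{bad} otherwise. We say that $x$ \emph{belongs} to $(p,r)$ if $r \leq \dist(x,P)$ and $d(x,p) < 3r$.

\begin{lemma}\label{lem:nodes}
Every $x \notin P$ belongs to a node, and there are at most $C(L,\delta)\,\#P$ bad nodes.
\end{lemma}

\begin{proof}
The points $p_j$ with $R_j > r$ are $r$-separated, and every point of $P$ is within distance $r$ of one of them. Taking $r \leq \dist(x,P) < 2r$ proves the first assertion.

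For a fixed $p$, monotonicity shows that the second condition in \eqref{eqn:good} fails for at most $C\delta^{-1}\log L$ radii. Suppose the first condition fails for $(p_j,r)$. Within distance $r/2L$ of the offending point there is a $p_i$ with $R_i > r/2L$. Then $i \neq j$ and $d(p_i,p_j) \leq 2Lr$. So $l = \max\{i,j\}$ satisfies
\[
r/2L < R_l \leq 2Lr, \qquad d(p_l,p_j) \leq 2Lr .
\]
Given $l$, there are at most $C\log L$ choices of $r$. By separation there are then at most $CL^{n+1}$ choices of $j$.
\end{proof}

\begin{lemma}\label{lem:annulus}
There are $\delta_1,c_1,r_1 > 0$ with the following property. Suppose $r \leq r_1$, $\theta(p,16r) - \theta(p,r/4) \leq \delta_1$, and $M$ is stable in $B_{r/100}(z)$ whenever $r/4 \leq d(z,p) \leq 16r$. Then $r_M \geq c_1 r$ on $\{r \leq d(\cdot,p) \leq 4r\}$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $\delta_1,c_1,r_1 \to 0$, and rescale so that $r = 1$. A subsequential limit is dilation invariant in $\{1/4 < |x| < 16\}$, by the monotonicity formula. Its singular set in this annulus is discrete, and hence empty. So the convergence is in $C^3$ there, which is a contradiction.
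\end{proof}

This is where the restriction $n \leq 7$ enters.

\begin{lemma}\label{lem:stable}
Let $Y \subset N$ have diameter at most $s \leq r_1$, and suppose $M$ is stable in $B_{20s}(y)$ for every $y \in Y$. Then there is a set $P$ of at most $C$ points such that $r_M \geq c\,\dist(\cdot,P)$ on $Y$.
\end{lemma}

\begin{proof}
We induct on the integer $j \leq C$ for which $\theta(y,16s) \leq j\delta_1$ on $Y$. If $j = 0$ then $r_M \geq s$ on $Y$, and any one point of $Y$ will do.

Let $j \geq 1$, and consider pairs $(p,t) \in Y \times (0,s]$ with $\theta(p,t) > (j-1)\delta_1$. For such a pair, Lemma \ref{lem:annulus} applies at all radii in $[4t,s]$, and gives
\[
r_M \geq c_1 d(\cdot,p) \quad \text{on } Y \setminus B_{4t}(p) .
\]
Let $t_*$ be the infimum of $t$ over these pairs, or $t_* = s$ if there are none. If $t_* = 0$, let $t \to 0$ and take $P$ to consist of a limit point of the corresponding $p$.

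If $t_* > 0$, choose a pair with $t \leq 2t_*$, if there is one, and put $p$ in $P$. The part of $Y$ not yet treated has diameter at most $16t_*$. It is a union of at most $C$ sets of diameter at most $t_*/32$, and on these $\theta(y,t_*/2) \leq (j-1)\delta_1$. Apply the inductive hypothesis to each of them.
\end{proof}

\begin{proposition}\label{prop:points}
There is a set $P \subset N$ with $\#P \leq C(1+I)$ and $r_M \geq c\,\dist(\cdot,P)$ on $N$.
\end{proposition}

\begin{proof}
Consider the unstable balls of radius at most $r_*$. By local stability their radii are bounded away from $0$. Choose disjoint ones successively, each time taking a ball whose radius is at most twice the infimum among those still available. The process stops after at most $I$ steps. Let $P_0$ be the set of centers. Every unstable ball $B_r(x)$ meets a chosen ball of radius at most $2r$. Therefore
\begin{equation}\label{eqn:pierce}
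M \text{ is stable in } B_r(x) \text{ whenever } r \leq \min\{r_*,\dist(x,P_0)/3\} .
\end{equation}

Take $L = 100$, $\delta = \delta_1$ and $\bar r = \min\{r_1,r_*/100\}$. Add at most $C$ points to $P_0$ to obtain an $\bar r$-dense set $P_1$, and apply Lemma \ref{lem:nodes} to it.

If $x$ belongs to a good node, then \eqref{eqn:pierce} and Lemma \ref{lem:annulus} give $r_M(x) \geq c\,\dist(x,P_1)$. The points belonging to a bad node $(p,r)$ form a union of at most $C$ sets of diameter at most $r/60$. By \eqref{eqn:pierce}, Lemma \ref{lem:stable} applies to each of these. Add the resulting points to $P_1$. Since there are at most $C(1+I)$ bad nodes, this proves the Proposition.
\end{proof}

\section{Necks}\label{sec:necks}

Let $P$ be as in Proposition \ref{prop:points}; note that $\sing M \subset P$. For constants $L,\delta,\bar r$ to be chosen, enlarge $P$ to be $\bar r$-dense. This preserves the inequality of Proposition \ref{prop:points}, with the same $c$.

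A \emph{run} is a maximal family of good nodes $(p,r)$ with a common center and consecutive dyadic radii $s \leq r \leq R$. We allow $s = 0$. Its \emph{annulus} is $\{x \neq p : s \leq d(x,p) \leq R\}$. For every run,
\begin{equation}\label{eqn:run}
\theta(p,LR) - \theta(p,s/L) \leq \delta, \qquad |A| \leq \frac{C}{d(\cdot,p)} \ \text{ on } \ \{2s/L < d(\cdot,p) < LR/2\} .
\end{equation}

The annuli of distinct runs are disjoint. This is clear if they have the same center. Otherwise suppose $x$ lies in both, and choose good nodes $(p,r)$, $(p',r')$ with $r \leq d(x,p) \leq 2r$ and $r' \leq d(x,p') \leq 2r'$. Then $\dist(x,P)$ lies in both $[r/2,2r]$ and $[r'/2,2r']$. Hence $r/4 \leq \min\{r,r'\} < d(p,p') \leq 10r$, contradicting \eqref{eqn:good}.

The next statement is a variant of \cite[Theorem 6.3]{Ede}. Our cones need not be stable, so we give a proof. It uses a discrete form of Simon's argument, in the manner of \cite{CoMi}.

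\begin{proposition}\label{prop:neck}
There are $L,\delta,\bar r,m_0$, and a finite set $\cL$ of smooth closed hypersurfaces of $S^n$, all depending only on $(N,h,\Lambda)$, so that the following holds. Take a run and a chart containing $B_R(p)$, translated so that $p = 0$. Suppose $\{a \leq t \leq b\}$ lies in the annulus of the run, where $b = \infty$ is allowed. Then in this region $M$ is the union of the graphs over some $\Sigma \in \cL$ of functions
\[
v_1 < \dots < v_m, \qquad 0 \leq m \leq m_0, \qquad |v_k|_{C^2} \leq \tau_\Sigma/2 .
\]
If $b = \infty$ and $p \in \sing M$, then $m = 1$.
\end{proposition}

\begin{proof}
The last assertion follows from the others and Ilmanen's maximum principle, since the closures of two sheets would be stationary and would meet only at $p$.

Choose $\Sigma_1,\Sigma_2,\dots$ so that every smooth closed connected hypersurface of $S^n$ is a graph over some $\Sigma_k$ with $C^2$ norm less than $\tau_{\Sigma_k}/2$. This is possible because the space of such hypersurfaces is second countable. If the Proposition fails, there are counterexamples $M_i$ with $\cL = \{\Sigma_1,\dots,\Sigma_i\}$, $m_0 = i$, $L_i \to \infty$, $\delta_i \to 0$ and $L_i\bar r_i \to 0$.

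Make a linear change of coordinates so that $g_i(0)$ is Euclidean, and dilate so that $R = 1$. The first three derivatives of $g_i$ are then bounded by numbers $\gamma_i$ with $L_i\gamma_i \to 0$. The linear changes subconverge. So it suffices to show that, along a subsequence, $M_i \cap \{-1 \leq t \leq T_i^*\}$ consists of a fixed number of graphs over a fixed smooth cone, with $C^2$ norms tending to $0$. Here $T_i^* = 1 - \log s_i$.

By \eqref{eqn:run}, for any finite $t_i \in [0,T_i^*]$ the hypersurfaces $e^{t_i}M_i$ subconverge in $C^3_{loc}(\R^{n+1} \setminus \{0\})$ to a smooth embedded minimal cone with multiplicity, possibly empty. Its link is connected by Frankel's theorem, and is two-sided, so the sheets are ordered global graphs. Let $m\,C(\Sigma)$ be the limit for $t_i = 0$. Take $\eta$ small enough for \eqref{eqn:loj}. Let $T_i$ be the supremum of those $T \leq T_i^*$ for which $M_i \cap \{-1 \leq t \leq T\}$ consists of $m$ graphs over $\Sigma$ with $C^3$ norm at most $\eta$. We claim that each sheet $v$ satisfies
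\begin{equation}\label{eqn:drift}
\sup_{0 \leq t < T_i - 1} \|v(\cdot,t)\|_{L^2(\Sigma)} \to 0 \quad \text{as } i \to \infty .
\end{equation}
Given this, every limit of $e^{t_i}M_i$ with $t_i \leq T_i$ agrees with $m\,C(\Sigma)$ on an annulus, and so everywhere. It follows that $T_i = T_i^*$ for large $i$ and that the norms tend to $0$, as required.

We prove \eqref{eqn:drift}. We drop the index $i$, write $\|\cdot\|$ for the $L^2(\Sigma)$ norm, and let constants depend on $\Sigma$. Let $S$ be the graph of $v$. Its Euclidean mean curvature $H$ satisfies
\[
|x||H| + |\del_t(|x|H)| \leq C\gamma e^{-t} .
\]
Define
\[
F(t) = e^{nt}\int_{S \cap \{|x| = e^{-t}\}} |x^T| + C_0\gamma e^{-t} .
\]
We have $\dv_S(x/|x|^n) = n|x^\perp|^2/|x|^{n+2}$, and $|x^\perp|/|x|$ is comparable to $|\dot v|$. So for $C_0$ large, the divergence theorem gives
\begin{equation}\label{eqn:flux}
-F' \geq c\,(\|\dot v\|^2 + \gamma e^{-t}), \qquad |F - \cE(v)| \leq C(\|\dot v\|^2 + \gamma e^{-t}) .
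\end{equation}
The same identity, the monotonicity formula for $M_i$, and \eqref{eqn:run} show that the total decrease of $F$ on $[0,T_i)$ tends to $0$.

For integers $k \geq 0$ with $k+1 < T_i$, put $a_k = (F(k) - F(k+1))^{1/2}$. The mean curvature equation gives
\[
|\cN(v)| \leq C(|\dot v| + |\nabla\dot v| + |\ddot v| + \gamma e^{-t}) .
\]
Differentiating the equation in $t$ shows that $\dot v$ solves a linear elliptic equation with right-hand side $O(\gamma e^{-t})$. By \eqref{eqn:flux} and the Caccioppoli inequality, there is a $t \in [k,k+1]$ at which $\|\dot v\| + \|\cN(v)\| \leq Ca_k$. Combining this with \eqref{eqn:loj} and \eqref{eqn:flux}, we get
\[
|F - \cE(0)|^{1-\vartheta} \leq Ca_k \quad \text{on all of } [k,k+1] .
\]
Let $G = \sgn(F - \cE(0))\,|F - \cE(0)|^\vartheta$. The last inequality gives $G(k) - G(k+1) \geq ca_k$. Hence $\sum_k a_k$ is at most $C$ times the $\vartheta$-th power of the total decrease of $F$, and so tends to $0$. Since $\int_k^{k+1}\|\dot v\|\,dt \leq Ca_k$ and $\|v(\cdot,0)\| \to 0$, we obtain \eqref{eqn:drift}.
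\end{proof}

Fix these constants from now on. By Lemma \ref{lem:nodes}, there are at most $C(1+I)$ bad nodes and at most $C(1+I)$ runs.

\section{Counting}\label{sec:count}

From here on, balls and curvatures refer to $h$, except for the annuli of the runs. For $j \geq 0$ fix a maximal $2^{-j}$-separated set $X_j \subset N$.

Call $B_s(x)$, $s \leq 1/2$, a \emph{tame ball} for a hypersurface $M'$ if in $B_{2s}(x)$ the hypersurface is properly embedded and $C^3$, has $|A| \leq C/s$, and has area at most $Cr^n$ in every ball of radius $r$ contained in $B_{2s}(x)$. Call $B_{2^{-j}}(p)$ a \emph{cone ball} if $p \in X_j$ and, in the doubled ball, $M'$ is given in one of our charts by $p + C(\Sigma)$ with $\Sigma \in \cL$.

\begin{proposition}\label{prop:normal}
$M$ is equivalent to a hypersurface $M'$ for which $N$ is covered by at most $C(1+I)$ tame balls and cone balls. The cone balls have disjoint doubles, and their centers are the points of $\overline{M'} \setminus M'$.
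\end{proposition}

\begin{proof}
Each $p \in P$ has a run with $s = 0$. If $p \notin \sing M$, truncate this run at a positive radius $s < r_M(p)/100$.

Since the annuli of the runs are disjoint, the balls that they bound are nested or disjoint. Choose a chart containing each maximal ball, and use it for all the runs inside that ball. For each run let $\{a \leq t \leq b\}$ be the largest chart annulus about $p$ inside the annulus of the run. Then $e^{-a}$ is comparable to $R$, and $e^{-b}$ to $s$. If $b - a \geq 10$, we call this region a neck. Every other run has at most $C$ nodes.

\emph{Step 1: straightening.} In each neck take a cutoff $\chi(t)$ with bounded derivatives, equal to $1$ on $[a+2,b-2]$ and supported in $[a+1,b-1]$. Deform the sheets by
\[
v_k^\lambda = (1 - \lambda\chi)v_k + \lambda\chi\,\frac{(k-1)\tau_\Sigma}{m}, \qquad 0 \leq \lambda \leq 1 .
\]
They remain strictly ordered. So if $b < \infty$, the deformation extends to an ambient isotopy supported in the neck.

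If $b = \infty$ then $m = 1$. In normal coordinates $(\omega,u,t)$ about the cone we use the maps $u \mapsto u - \lambda\chi(t)\psi(u)v_1(\omega,t)$. Here $\psi$ equals $1$ on $[-\tau_\Sigma,\tau_\Sigma]$, is supported in $(-3\tau_\Sigma,3\tau_\Sigma)$, and has $|\psi'| \leq 1/\tau_\Sigma$. These maps preserve $t$ and have bounded derivative and inverse derivative, so they are bi-Lipschitz up to $p$.

The new hypersurface is conical in each region $\{a+2 \leq t \leq b-2\}$. It still has bounded area ratios, and curvature at most $C/\dist(\cdot,P)$.

Let $N_0$ be the complement of $\sing M$ and of all the regions $\{a+5/2 < t < b-5/2\}$. A point of $N_0$ either belongs to a bad node, or belongs to a node within $C$ steps of an end of its run, or lies within $Cs$ of the center of a truncated run. Therefore $N_0$ is covered by $C(1+I)$ tame balls. After subdividing them, we may assume that their doubles miss all the regions $\{a+3 \leq t \leq b-3\}$.

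\emph{Step 2: shortening.} For each neck with $b < \infty$, take a smooth function $f$ with $f' > 0$ such that
\[
f(t) = t \ \text{ for } t \leq a+3, \qquad f(t) = t - (b-a-10) \ \text{ for } t \geq b-3 .
\]
The radial map $t \mapsto f(t)$ is a diffeomorphism of $N$ isotopic to the identity. It is a homothety of the chart on the inner ball. It carries the conical region to the region $\{a+2 \leq t \leq a+8\}$, where the image hypersurface consists of the same cones.

Compose all these maps, applying inner ones first. On each tame ball from Step 1, the composition is the identity or a homothety of a single chart. So the image of that ball is covered by $C$ tame balls. The image of each region $\{a+5/2 \leq t \leq b-5/2\}$ is covered by $C$ tame balls as well, since $\cL$ is finite.

\emph{Step 3: the singular points.} What remains uncovered is, for each singular point, a chart ball of some radius $r$ in which the hypersurface is an exact cone from our list. Take $2^{-j}$ to be a small fixed multiple of $r$, up to a factor of $2$. Move the vertex to the nearest point of $X_j$ by a diffeomorphism which is supported in the concentric ball of radius $r/2$, is a translation on the ball of radius $r/4$, and is $C^2$-close to the identity at scale $r$. The chart ball is now covered by one cone ball and $C$ tame balls.
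\end{proof}

The sheets of $M'$ may be arbitrarily close together. The next lemma pushes them apart. By \emph{reach} we mean the normal injectivity radius.

\begin{lemma}\label{lem:separate}
Let $S$ be a properly embedded $C^3$ hypersurface in a complete smooth manifold of bounded geometry. Suppose $|A| \leq C$ and that $S$ has area at most $C$ in unit balls. For every sufficiently small $\eps$, there is an isotopy of $S$ through embedded normal graphs to a hypersurface with bounded curvature and reach bounded below. The bounds depend only on $\eps$ and the given constants. Points of $S$ with no other sheet within $2\eps$ do not move.
\end{lemma}

\begin{proof}
Fix a small $\eps_0$, and let $\eps \ll \eps_0$. The components of $S \cap B_{\eps_0}(x)$ that meet $B_{10\eps}(x)$ are $m \leq C$ graphs. They are disjoint and have bounded curvature, so they are nearly parallel in $B_{10\eps}(x)$. Orient them coherently, and order them so that their signed distance functions satisfy $d_1 > \dots > d_m$ on $B_{5\eps}(x)$.

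Let $\chi \geq 0$ be an even cutoff, equal to $1$ on $[-\eps/2,\eps/2]$ and supported in $(-\eps,\eps)$. Put
\[
F_i = d_i - \lambda\sum_{j}\sgn(i-j)\,\chi(d_j), \qquad 0 \leq \lambda \leq \lambda_0 .
\]
Choose $\lambda_0 > 0$ so that $|F_i - d_i| \leq \eps/10$ and $|\nabla F_i - \nabla d_i| \leq 1/10$. Then $\{F_i = 0\}$ is a normal graph over the $i$-th sheet, with bounded curvature. Its definition involves only the sheets within distance $\eps$ of a given point, and it is unchanged if all orientations are reversed. So these graphs fit together globally. For $i < k$,
\[
F_i - F_k \geq d_i - d_k + \lambda(\chi(d_i) + \chi(d_k)) .
\]
Thus $F_k < -\lambda$ on $\{F_i = 0\}$. The sheets therefore stay disjoint, and for $\lambda = \lambda_0$ they are at least $\lambda_0/2$ apart.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Let $B_{s_i}(x_i)$ be the balls of Proposition \ref{prop:normal}, and define the $1$-Lipschitz function
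\[
\rho(x) = \max_i\,(2s_i - d(x,x_i)) \in (0,1] .
\]
Since $\rho \geq s_i$ on $B_{s_i}(x_i)$, we have $\int_N \rho^{-n-1} \leq C(1+I)$. At the center of a cone ball of radius $s$ we have $\rho = 2s$.

\emph{Step 1: the code.} Make the pairs $(j,x)$, $x \in X_j$, into a forest by giving each pair with $j \geq 1$ a parent $(j-1,x')$ with $d(x,x') \leq 2^{1-j}$. This forest has bounded degree and boundedly many roots. The set
\[
\cT = \{(j,x) : x \in X_j,\ \rho(x) \leq 2^{2-j}\}
\]
is closed under taking parents. For $(j,x) \in \cT$ we have $\rho \leq 5 \cdot 2^{-j}$ on $B_{2^{-j-1}}(x)$, and for fixed $j$ these balls are disjoint. So
\[
\#\cT \leq C\int_N \sum_{j\,:\,2^{-j} \geq \rho/5} 2^{j(n+1)} \leq C\int_N\rho^{-n-1} \leq C(1+I) .
\]
Every cone ball $B_{2^{-j}}(p)$ gives a vertex $(j,p) \in \cT$, which we label by its chart and its $\Sigma \in \cL$. The \emph{code} of $M'$ is $\cT$ with these labels. A code is specified by listing, at each vertex in turn, its label and the set of its children that lie in $\cT$. Hence there are at most $C^{1+I}$ codes.

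If $\rho_1$ and $\rho_2$ give the same $\cT$, then $\rho_2 \leq 10\rho_1$. Indeed, given $x$, choose $j$ with $\rho_1(x) \leq 2^{-j} < 2\rho_1(x)$, and $x' \in X_j$ within $2^{-j}$ of $x$. Then $(j,x') \in \cT$, so $\rho_2(x) \leq 5 \cdot 2^{-j}$.

\emph{Step 2: hypersurfaces with a given code.} Fix a code, and one function $\rho$ that produces it. The code determines the set $Z$ of singular points and the cone balls $B_s(p)$, $p \in Z$. Choose a smooth function $\hat\rho$ on $N \setminus Z$ which is comparable to $\min\{\rho,\dist(\cdot,Z)\}$ and satisfies $|\nabla^k\hat\rho| \leq C_k\hat\rho^{1-k}$. Then $\hat h = \hat\rho^{-2}h$ is complete and has bounded geometry. For any fixed $\kappa > 0$, the complement of the balls $B_{\kappa s}(p)$ has $\hat h$-volume at most $C_\kappa(1+I)$.

Every $M'$ with this code satisfies the hypotheses of Lemma \ref{lem:separate} in the metric $\hat h$. To see this at a point $x$, use the ball that attains the maximum in the definition of the function $\rho$ belonging to $M'$. All these $M'$ coincide in the balls $B_{2s}(p)$, where they are cones from a finite list. For small $\eps$, Lemma \ref{lem:separate} therefore gives equivalent hypersurfaces $M''$ of reach at least $c$, which still coincide in the balls $B_s(p)$.

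Take $\eta \ll c$, and cover the complement of the balls $B_{s/2}(p)$ by $C(1+I)$ $\hat h$-balls of radius $\eta$. Record which of these balls meet $M''$. Two hypersurfaces with the same record are at Hausdorff distance at most $2\eta$. By the bound on their reach, one is the normal graph over the other of a function that vanishes near $Z$. So they are equivalent. There are at most $2^{C(1+I)}$ records, and this proves (1).

\emph{Step 3: Betti numbers.} In the metric induced by $\hat h$, the manifold $M''$ has bounded curvature and convexity radius at least $c$. Its area outside the balls $B_{\kappa s}(p)$ is at most $C_\kappa(1+I)$. If $Z = \emptyset$, a rescaling of this metric is the one required in (2).

In general, for a small fixed $\kappa$, the part of $M''$ outside the balls $B_{\kappa s}(p)$ contains a deformation retract of $M''$. Cover that part by $C(1+I)$ small convex balls with bounded overlap. The nerve of the cover has at most $C(1+I)$ simplices, and the homology of the union surjects onto that of $M''$. This bounds the Betti numbers of $M$. Finally, $\overline M$ is obtained from the retract by attaching at most $C(1+I)$ cones over members of $\cL$.
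\end{proof}

\section{Hypersurfaces near the Simons cylinder}\label{sec:tube}

We now work in dimension $9$, in a tube $U = \{r < r_0\}$ about a circle $Z = \{r = 0\}$. The metric is
\[
dr^2 + a(r)^2 g_{S^7} + b(r)^2dy^2, \qquad y \in \R/2\pi\mathbb{Z},
\]
and we treat two cases together. In the flat case $(a,b) = (r,1)$ and $r_0 = 1$. In the round case $(a,b) = (\sin r,\cos r)$ and $r_0 = 1/20$, so that $U$ is a tube about a great circle of $S^9$. In both cases the tubes $\{r < r'\}$, $r' \leq r_0$, are strictly mean convex.

Let $\rho = r$ in the flat case and $\rho = 2\tan(r/2)$ in the round case. Then $\rho' = \rho/a$ and $a \leq \rho$. Put $\rho_0 = \rho(r_0)$. Write the directions normal to $Z$ as $(x,\xi) \in \R^4 \times \R^4$, and set
\[
q = \frac{|x|^2 - |\xi|^2}{|x|^2 + |\xi|^2} .
\]
On $S^7$ we have $|\nabla q|^2 = 4(1-q^2)$ and $\Delta q = -16q$. The hypersurface $\{q = 0\}$ is minimal and is singular along $Z$.

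Our barrier is a tilted, $y$-dependent version of the subcalibrations of the Simons cone in \cite{BDG}, \cite{DPP}, \cite{DPM}.

\begin{lemma}\label{lem:barrier}
Let $0 \leq \alpha \leq 1/2$ and $0 < \varrho \leq \rho_0$. Let $\beta(y) \geq 0$ be a smooth function with
\begin{equation}\label{eqn:beta}
2\beta'' \leq \tfrac18\rho^{-2}\beta + 12\alpha\rho^{3/2} \quad \text{for all } \rho > 0 .
\end{equation}
Put $\Phi = \rho^{7/2}(\alpha - q) - \beta(y)$. Suppose $E$ minimizes perimeter among sets agreeing with it outside $\{\rho \leq \varrho\}$, and that its exterior trace on $\{\rho = \varrho\}$ contains $\{\Phi > 0\}$. Then $E \supset \{\Phi > 0,\ \rho < \varrho\}$ up to a null set.
\end{lemma}

\begin{proof}
Write $w = \alpha - q$ and $\Psi = \rho^{7/2}w$, and put
\[
W^2 = \tfrac{49}4w^2 + 4(1-q^2), \qquad \sigma = \frac{4(1-q^2)}{W^2} \in [0,1], \qquad \mu = 7a' + \frac{ab'}{b} .
\]
Then $|\nabla\Psi| = \rho^{7/2}W/a$. Let $H_0 = \dv(\nabla\Psi/|\nabla\Psi|)$. Where $w \geq 0$, direct computation and our choice of $r_0$ give
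\begin{align*}
aWH_0 &= \left(\tfrac72\mu - 16 - \tfrac{33}4\sigma\right)w + (16 - 4\sigma)\alpha \geq \tfrac18w + 12\alpha, \\
a^2\rho^{-7/2}\left(\Delta\Psi + \langle\nabla\log b,\nabla\Psi\rangle\right) &= \left(\tfrac72\left(\tfrac72 + 6a' + \tfrac{2ab'}{b}\right) - 16\right)w + 16\alpha \geq 0 .
\end{align*}
The field $Y = \nabla\Phi/|\nabla\Phi|$ is smooth on $\{\Phi \geq 0\} \setminus Z$, and
\[
|\nabla\Phi|^3\dv Y = |\nabla\Psi|^2\left(|\nabla\Psi|H_0 - \frac{\beta''}{b^2}\right) + \frac{\beta'^2}{b^2}\left(\Delta\Psi + \langle\nabla\log b,\nabla\Psi\rangle\right) .
\]
On $\{\Phi > 0\}$ we have $\rho^{7/2}w > \beta$, and $b^2 \geq 1/2$. So \eqref{eqn:beta} gives $\dv Y > 0$ there.

Let $B = \{\Phi > 0,\ \rho < \varrho\}$. The outer normal of $B$ along $\{\Phi = 0\}$ is $-Y$. Apply the divergence theorem on $B \setminus E$; the axis is negligible, since $|Y| = 1$ and $\haus^8(Z) = 0$. Using the hypothesis on the trace, we get
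\[
\int_{B \setminus E}\dv Y \leq \mathrm{Per}(E) - \mathrm{Per}(E \cup B) \leq 0 .
\]
So $B \setminus E$ is null.
\end{proof}

Fix a large integer $m$. Minimize perimeter in a slightly larger tube among the sets that agree with $\{q < \eps\cos my\}$ outside $U$. A union of minimizers is a minimizer, so there is a largest one, $E_\eps$. It is invariant under every isometry preserving the data. These include $O(4) \times O(4)$, the reflection $y \mapsto -y$, and translation in $y$ by $2\pi/m$. We identify $E_\eps$ with its open representative.

\begin{proposition}\label{prop:tube}
For small $\eps > 0$, depending on $m$, the hypersurface $\del E_\eps \cap \overline U$ is smooth and connected, and its fourth Betti number is at least $2m-2$. As $\eps \to 0$ it converges to $\{q = 0\}$ in area, and smoothly on compact subsets of $\{0 < r \leq r_0\}$.
\end{proposition}

\begin{proof}
\emph{Step 1: linearization.} Apply Lemma \ref{lem:barrier} with $\alpha = 0$ and $\beta = \eps\rho_0^{7/2}$. Apply it again to the complement of $E_\eps$, with $x$ and $\xi$ exchanged. This gives
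\[
|q| \leq \eps(\rho_0/\rho)^{7/2} \quad \text{on } \del E_\eps .
\]
Hence $E_\eps \to \{q < 0\}$, with convergence of perimeters. By mean convexity and Allard's interior and boundary regularity theorems \cite{All}, the convergence is smooth on compact subsets of $\{0 < r \leq r_0\}$. On such sets $\del E_\eps$ is a graph $q = \eps v_\eps(r,y)$.

By Schauder estimates, $v_\eps$ subconverges smoothly to a solution of the Jacobi equation
\[
\frac{(a^8bv_r)_r}{a^8b} + \frac{v_{yy}}{b^2} + \frac{12v}{a^2} = 0, \qquad |v| \leq (\rho_0/\rho)^{7/2}, \qquad v(r_0,y) = \cos my .
\]
Each Fourier coefficient of $v$ solves an ODE with a regular singular point at $r = 0$ and exponents $-3$ and $-4$. By the bound on $v$, it is $O(r^{-3})$. The function $\rho^{-7/2}$ is a strict supersolution, because $\frac{49}4 - \frac72\mu + 12 < 0$. Apply the maximum principle to the quotient of each coefficient by $\rho^{-7/2}$, which tends to $0$ at $r = 0$. We conclude that
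\[
v_\eps \to V(r)\cos my, \qquad V > 0 .
\]

\emph{Step 2: the axis alternates sides.} Put $\varrho = 1/(14m)$, let $V_0$ be the value of $V$ at $\rho = \varrho$, and set
\[
\zeta = 1 - \cos my, \qquad \alpha = \eps V_0/2, \qquad \beta = 2\alpha\varrho^{7/2}\zeta^2 .
\]
Since $(\zeta^2)'' \leq 6m^2\zeta$, the left side of \eqref{eqn:beta} is at most $24\alpha m^2\varrho^{7/2}\zeta$. Distinguishing the cases $\rho^{7/2} \leq \beta/\alpha$ and $\rho^{7/2} \geq \beta/\alpha$, we see that the right side is at least
\[
\tfrac18\alpha(\beta/\alpha)^{3/7} \geq \tfrac18\alpha\varrho^{3/2}\zeta .
\]
As $192m^2\varrho^2 \leq 1$, inequality \eqref{eqn:beta} holds.

On $\{\rho = \varrho\}$ the set $\{\Phi > 0\}$ is $\{q < \frac12\eps V_0(1 - 2\zeta^2)\}$. We have $(1-\zeta) - \frac12(1 - 2\zeta^2) \geq \frac14$. So by Step 1 this set lies in $E_\eps$ for small $\eps$. Lemma \ref{lem:barrier} gives
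\begin{equation}\label{eqn:tilt}
E_\eps \supset \{q < \alpha - 2\alpha(\varrho/\rho)^{7/2}\zeta^2,\ \ 0 < \rho < \varrho\} .
\end{equation}

Let $y_j = 2\pi j/m$, and note that $\zeta^2 = O(|y - y_j|^4)$. Suppose the point of $Z$ with $y = y_j$ lay on $\del E_\eps$. By \eqref{eqn:tilt}, a tangent cone there would be a minimizing set in $\R^9$ containing $\{q < \alpha\}$, with the origin on its boundary. Comparison with the minimizing set $\{q < 0\}$ contradicts Simon's maximum principle. So this point lies in $E_\eps$.

Hence $E_\eps$ contains the whole $4$-disc $\{x = 0,\ \rho \leq \varrho,\ y = y_j\}$. The same argument, applied to the complement, shows that $\overline{E_\eps}$ misses the disc $\{\xi = 0,\ \rho \leq \varrho,\ y = y_j + \pi/m\}$.

\emph{Step 3: smoothness.} The singular set has dimension at most $1$, and the orbits of $O(4) \times O(4)$ off $Z$ have dimension at least $3$. So the singular set lies in $Z$. By mean convexity, every component of the regular part reaches $\del U$. The regular part is therefore connected.

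We claim that the slices of $E_\eps$ decrease as $y$ runs from $0$ to $\pi/m$. Work on the quotient circle of length $2\pi/m$. For $0 < \lambda < \pi/m$, let $E'$ be the reflection of $E_\eps$ in $\{y = \lambda\}$. Form the polarization, which equals $E_\eps \cup E'$ for $\lambda - \pi/m < y < \lambda$ and $E_\eps \cap E'$ on the other half. It has the same exterior data and the same volume as $E_\eps$, and no more perimeter (see \cite{BrSo}). By maximality it equals $E_\eps$. This proves the claim.

Thus the Jacobi field $\phi = \langle\del_y,\nu\rangle$, with $\nu$ the outer normal, is nonnegative for $0 < y < \pi/m$. It is analytic and does not vanish identically, so it is positive on the regular part in this sector.

By Step 2, the singular points in the closed sector lie in the interior of a region $D = \{r \leq r_0/2,\ \kappa \leq y \leq \pi/m - \kappa\}$, for some $\kappa > 0$. So $\phi \geq \phi_0 > 0$ on $\del E_\eps \cap \del D$. Now $\phi$ is bounded, and
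\[
\Delta\phi = -(|A|^2 + \mathrm{Ric}(\nu,\nu))\phi \leq 0 .
\]
The singular set has zero capacity, so testing with $(\phi_0 - \phi)_+$ gives $\phi \geq \phi_0$ in $D$. Hence near $Z \cap D$ the boundary is a Lipschitz graph in the $y$ direction, and is therefore smooth. The other sectors follow by symmetry.

\emph{Step 4: homology.} For $0 \leq j \leq m-2$ consider the $4$-spheres
\begin{align*}
S_j &= \del\{x = 0,\ \rho \leq \varrho,\ y_j \leq y \leq y_{j+1}\}, \\
S_j' &= \del\{\xi = 0,\ \rho \leq \varrho,\ y_j \leq y - \pi/m \leq y_{j+1}\} .
\end{align*}
By Steps 1 and 2, $S_j \subset E_\eps$ and $S_j' \cap \overline{E_\eps} = \emptyset$. The $5$-ball bounded by $S_j$ meets $S_i'$ once, transversally, if $i = j$ or $i = j-1$, and misses it otherwise. So the linking matrix is triangular with diagonal entries $\pm1$. Consequently the $S_j$ are independent in $H_4(\overline{E_\eps} \cap \overline U)$, and the $S_j'$ are independent in $H_4(\overline U \setminus E_\eps)$. Since $H_4(U) = H_5(U) = 0$, the Mayer--Vietoris sequence identifies $H_4(\del E_\eps \cap \overline U)$ with the direct sum of these two groups.
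\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main3}]
In the flat case, $U$ contains an isometric copy of $B_1 \subset \R^9$ centered on $Z$. The ball $B_{1/2}$ contains at least $cm$ consecutive pairs $S_j,S_j'$. So Step 4, applied in that ball, gives $b_4(\del E_\eps \cap B_{1/2}) \geq cm$. Let $m \to \infty$, with $\eps \to 0$ sufficiently fast.
\end{proof}

\section{Closed examples}\label{sec:closed}

Write points of $S^9$ as $(x,\xi,z) \in \R^4 \times \R^4 \times \R^2$. Let $M_* = \{|x| = |\xi|\}$, with singular circle $Z = \{x = \xi = 0\}$. Let $r$ be the distance to $Z$, and put $\Omega = M_* \cap \{r \geq r_0/2\}$.

\begin{lemma}\label{lem:surgery}
There is a constant $C_1$ with the following property. Let $m$ be large, $0 < \delta < r_0/4$, and $\cA = \{\delta/2 \leq r \leq \delta\}$. For small $\eps$ there are smooth closed connected hypersurfaces $M^\eps$, and smooth functions $f_\eps$ supported in $\cA$, such that:
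\begin{enumerate}
\item $M^\eps$ is minimal for $e^{2f_\eps}g_{\mathrm{round}}$, and equals $M_*$ in $\{r \geq \delta\}$.
\item As $\eps \to 0$, we have $f_\eps \to 0$ smoothly, and $M^\eps \to M_*$ in area and smoothly in $\cA$.
\item Every closed $8$-manifold containing $M^\eps \cap \overline U$ has $b_4 \geq 2m-4$.
\item For some $c_* > 0$ independent of $\eps$, the second variation $Q$ of $M^\eps$ satisfies
\begin{equation}\label{eqn:coercive}
Q(u) \geq c_*\int_{M^\eps \cap \cA}|u|^2 + \frac12\|u\|^2_{H^1(\Omega)} - C_1\int_\Omega|u|^2 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi(r)$ be a cutoff equal to $1$ near $\{r \leq \delta/2\}$ and to $0$ near $\{r \geq \delta\}$. Let $M^\eps$ be $\del E_\eps$ in $\{r \leq \delta/2\}$, the graph $q = \eps\chi v_\eps$ in $\cA$, and $M_*$ elsewhere.

Its mean curvature $H$ is supported in the interior of $\cA$ and tends to $0$ smoothly. In the metric $e^{2f}g_{\mathrm{round}}$ the mean curvature is $e^{-f}(H + 8\del_\nu f)$. So we may take
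\[
f_\eps = \psi(q)\,p_\eps(r,y)\,(q - \eps\chi v_\eps),
\]
where $\psi$ is a fixed cutoff equal to $1$ near $0$, and $p_\eps$ is determined by $8\del_\nu f_\eps = -H$. This gives (1) and (2). Item (3) follows from Proposition \ref{prop:tube} and Mayer--Vietoris, because the boundary $S^3 \times S^3 \times S^1$ has $b_4 = 2$.

Since $\del E_\eps$ is stable, it carries a positive Jacobi field $e^\ell$ on $\{r < 3r_0/4\}$. For small $\eps$, the Harnack inequality and smooth convergence bound $|\nabla\ell|$ on $\{r = r_0/2\}$ by an absolute constant. They also bound it on $\cA' = \{\delta/2 \leq r \leq r_0/2\}$ by a constant depending on $\delta$. On $\del E_\eps$, integration by parts and the Poincar\'e inequality for $e^{-\ell}u$ give
\begin{align*}
\int_{r \leq r_0/2}|\nabla u|^2 - (|A|^2+8)u^2 &= \int_{r \leq r_0/2}|\nabla u - u\nabla\ell|^2 + \int_{r = r_0/2}u^2\,\del_{\mathbf n}\ell \\
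&\geq c_\delta\|u\|^2_{H^1(\cA')} - C\int_{r = r_0/2}u^2 .
\end{align*}
Here $\mathbf n$ is the outer conormal, and $C$ is absolute.

Replacing $\del E_\eps$ by $M^\eps$, and the round metric by the perturbed one, changes the left side by $o(1)\|u\|^2_{H^1(\cA')}$ as $\eps \to 0$. So the same inequality holds on $M^\eps$, with $c_\delta/2$ in place of $c_\delta$ and $2C$ in place of $C$. Now add the contribution of $\Omega$ to $Q$, and absorb the boundary term by the trace inequality on $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}(1) and (2)]
Let $x' = (x_1,x_2)$, and let $O_t$ be the rotation
\[
(x',z) \mapsto (x'\cos t + z\sin t,\ -x'\sin t + z\cos t)
\]
fixing the other coordinates. On $O_tZ$ we have $|x| = |\sin t|$ and $\xi = 0$. Hence
\[
O_tZ \cap O_sM_* = \emptyset \qquad \text{for } 0 < |t-s| < \pi .
\]

Take $t_j = 2^{-j}$. The circle $O_{t_j}Z$ has positive distance from the closed set $M_* \cup \bigcup_{i \neq j}O_{t_i}M_*$. Let $\delta_j < r_0/4$ be less than a third of that distance. Then the $\delta_j$-tubes about these circles are disjoint, and each meets only its own copy of $M_*$.

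In the $j$-th tube apply Lemma \ref{lem:surgery}, rotated by $O_{t_j}$, with $\delta = \delta_j$ and $m = m_j \to \infty$. Choose $\eps_j$ so small that the conformal factor $f_j$ has $C^j$ norm at most $2^{-j}\eta$, where $\eta > 0$ is arbitrary. Then $f = \sum f_j$ is smooth and as small as we like. Each of the resulting hypersurfaces $M_j$ is minimal for $e^{2f}g_{\mathrm{round}}$.

Their areas are bounded, and $b_4(M_j) \to \infty$. By \eqref{eqn:coercive}, the index of $M_j$ is at most the number of Neumann eigenvalues of $\Omega$ below $2C_1$. This proves (1).

All the $M_j$ miss a fixed ball, so they lie in a common closed $9$-ball $B \subset S^9$. If $\dim N = 9$, embed $B$ in $N$ and extend the metric. If $\dim N = 9+k$ with $k \geq 1$, embed $B \times S^k$ in a chart of $N$, extend the product metric, and use the hypersurfaces $M_j \times S^k$. By \eqref{eqn:coercive}, the Jacobi eigenvalues of $M_j$ are at least $-C_1$. So if $S^k$ is small enough that its first positive eigenvalue exceeds $C_1$, the product has the same index as $M_j$. This proves (2).
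\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}(3)]
Taking a product with a closed manifold preserves stability, so it suffices to treat dimension $9$.

\emph{Step 1: a handle.} Let $\Xi$ be the normal velocity of the family $O_tM_*$. It is a Jacobi field, and on $M_*$ it is a nonzero constant multiple of $|x|^{-1}(x' \cdot z)\,\nu$. Its zero set has measure zero and divides $\Omega$ into two components.

Near any compact subset of $\{\Xi \neq 0\}$, the hypersurfaces $O_tM_*$ with $|t|$ small form a foliation. Following its orthogonal trajectories gives coordinates in which
\begin{equation}\label{eqn:fol}
g = \varphi^2dt^2 + h_t, \qquad \del_t(d\mathrm{vol}_{h_t}) = 0, \qquad \Xi = \del_t .
\end{equation}
Conversely, in any metric of this form the slices are minimal and $\del_t$ is a Jacobi field.

Choose small discs $D^\pm \subset \{r > r_0\}$, one in each of the two components. Take a thin neighborhood of $M_*$ which near these discs is a product with $(-t_0,t_0)$ in the coordinates \eqref{eqn:fol}. Delete $D^\pm \times (-t_0,t_0)$, and attach $S^7 \times [0,1] \times (-t_0,t_0)$ so that the coordinates $t$ match. Extend $\varphi > 0$ and $h_t$ over the handle. Then multiply $h_t$ by a positive function to restore \eqref{eqn:fol}.

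We obtain a Riemannian $9$-manifold containing minimal hypersurfaces $M_t$, for $|t|$ small, which are now one-sided. They are singular along $O_tZ$ and carry Jacobi fields $\Xi$. Let $\Omega_t$ be the part of $M_t$ outside $O_t\{r < r_0/2\}$. Because of the handle, $\Omega_0 \cap \{\Xi \neq 0\}$ is connected.

The surgery of Lemma \ref{lem:surgery} can be performed on each $M_t$. The proof of that lemma gives \eqref{eqn:coercive} for normal sections $u$, with $\Omega_t$ in place of $\Omega$, and with a constant $C_1$ independent of $t$, $m$ and $\delta$.

\emph{Step 2: stretching.} Choose a compact connected smooth domain $K$ in the interior of $\Omega_0 \cap \{\Xi \neq 0\}$, whose complement in $\Omega_0$ has very small measure. Let $K_t = K \times \{t\}$ in the coordinates \eqref{eqn:fol}. By the H\"older and Sobolev inequalities, we can arrange that for all small $t$
\[
C_1\int_{\Omega_t \setminus K_t}|u|^2 \leq \frac12\|u\|^2_{H^1(\Omega_t)} .
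\]

Replace $\varphi$ by $\kappa\varphi$, where the smooth function $\kappa \geq 1$ equals $1$ outside a small neighborhood of $K$ and equals a large constant near $K$. The metric still has the form \eqref{eqn:fol}. So the $M_t$ remain minimal and $\Xi$ remains a Jacobi field.

A graph $t = t' + \omega$ has area $\int(1 + \kappa^2\varphi^2|\nabla\omega|^2)^{1/2}$. Hence the second variation in the direction $u = \omega\,\del_t$ increases by $\int(\kappa^2-1)\varphi^2|\nabla\omega|^2$. Choose the constant value of $\kappa$ so large that, by the Poincar\'e inequality on $K_t$, this increase is at least $C_1\int_{K_t}\varphi^2\omega^2$ whenever $\int_{K_t}\omega = 0$. This choice is independent of $t$, $m$ and $\delta$.

After any surgery on $M_t$, inequality \eqref{eqn:coercive} now gives
\begin{equation}\label{eqn:meanzero}
Q(u) \geq c_*\|u\|^2 \qquad \text{if } u = \omega\,\del_t \text{ on } K_t \text{ with } \int_{K_t}\omega = 0 .
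\end{equation}
Here and below $\|\cdot\|$ is the $L^2$ norm on the part of the hypersurface in the shell $O_t\cA$.

\emph{Step 3: the remaining direction.} Fix $t$, $m$ and $\delta$. Extend $\Xi$ over the inserted piece as the normal part of the Killing field generating the rotations. Outside the shell it is a Jacobi field. In the shell, its image under the Jacobi operator tends to $0$ uniformly as $\eps \to 0$, by Lemma \ref{lem:surgery}(2).

Every normal section can be written as $u = \lambda\Xi + u'$, with $\lambda \in \R$ and $u'$ as in \eqref{eqn:meanzero}. So as $\eps \to 0$,
\[
Q(u) \geq c_*\|u'\|^2 - o(1)(\lambda^2 + \|u'\|^2) .
\]

Let $\psi_0 \geq 0$ be a cutoff supported in the shell, and positive at some point of $M_t$ where $\Xi \neq 0$. For a number $\eta > 0$, add $\eta\psi_0(q - \eps\chi v_\eps)^2$ to the conformal factor, in the coordinates rotated by $O_t$. This function vanishes to second order on the hypersurface, which therefore remains minimal. The second variation increases by at least $c\eta\int\psi_0|u|^2$. Moreover
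\[
c_*\|u'\|^2 + c\eta\int\psi_0|\lambda\Xi + u'|^2 \geq c'(\lambda^2 + \|u'\|^2)
\]
for some $c' > 0$ independent of $\eps$. So for every $\eta > 0$, the hypersurface is stable once $\eps$ is small enough.

Finally, perform these surgeries on $M_{t_j}$ for all large $j$, in disjoint tubes as in the proof of (1). Choose first $\eta_j$ and then $\eps_j$ so small that the $j$-th conformal factor has $C^j$ norm at most $2^{-j}$. The resulting metric is smooth. A compact neighborhood of $M_0$ with smooth boundary contains all these hypersurfaces from some $j$ on. Extend the metric to the double of this neighborhood.
\end{proof}

\section{Appendix: the linear rate is optimal}\label{sec:sharp}

\begin{proposition}
For $3 \leq n \leq 7$ there is a smooth metric on $T^n \times S^1$ with closed embedded minimal hypersurfaces $M_k$ of bounded area such that $b_1(M_k) \geq k-1$ and $\mindex(M_k) \leq Ck$.
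\end{proposition}

\begin{proof}
The catenoid in $\R^{n+1}$ has $\int|A|^n < \infty$. It consists of two graphs $t = \pm u_0(|z|)$, where $u_0 = u_\infty + O(|z|^{2-n})$ with corresponding bounds on derivatives.

Fix $k$ disjoint balls in the flat torus $T^n$. On the concentric balls of half the radius, let $u$ be the height function of the catenoid scaled by $\eps$. Outside the balls let $u = \eps u_\infty$, and interpolate with fixed cutoffs. Then $\{t = \pm u(z)\}$ consists of two tori joined by $k$ necks. Its mean curvature is supported in the interpolation regions, and is $O(\eps^{n-1})$ in every $C^l$ norm.

In those regions $u$ is comparable to $\eps$. So, as in Lemma \ref{lem:surgery}, the hypersurface becomes minimal after a conformal change with factor
\[
f = \psi(t)\,p(z)\,(t^2 - u(z)^2) .
\]
Here $\psi$ is an even cutoff equal to $1$ near $0$, with support as small as we like, and $p = O(\eps^{n-2})$ in every $C^l$ norm.

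Place the $k$-th hypersurface about the slice $t = 1/k$, with the supports of the conformal factors disjoint. Take $\eps_k$ so small that the factors sum to a smooth function, that the areas are bounded, and that $\int_{M_k}(1+|A|)^n \leq Ck$. For closed minimal hypersurfaces of dimension $n \geq 3$ in a fixed closed manifold, the index is at most $C\int(1+|A|)^n$ by \cite{ChTy}. This completes the proof.
\end{proof}

\begin{thebibliography}{CKM}

\bibitem[AMM]{AMM} N. S. Aiex, S. McCurdy, P. Minter, \emph{Quantitative estimates on the topology and singular set of prescribed mean curvature hypersurfaces}, arXiv:2602.19804.

\bibitem[All]{All} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972); \emph{On the first variation of a varifold: boundary behavior}, Ann. of Math. 101 (1975).

\bibitem[BDG]{BDG} E. Bombieri, E. De Giorgi, E. Giusti, \emph{Minimal cones and the Bernstein problem}, Invent. Math. 7 (1969).

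\bibitem[BrSo]{BrSo} F. Brock, A. Yu. Solynin, \emph{An approach to symmetrization via polarization}, Trans. Amer. Math. Soc. 352 (2000).

\bibitem[BuSh]{BuSh} R. Buzano, B. Sharp, \emph{Qualitative and quantitative estimates for minimal hypersurfaces with bounded index and area}, Trans. Amer. Math. Soc. 370 (2018).

\bibitem[CaKo]{CaKo} P. B. Callahan, S. R. Kosaraju, \emph{A decomposition of multidimensional point sets with applications to $k$-nearest-neighbors and $n$-body potential fields}, J. ACM 42 (1995).

\bibitem[Can]{Can} R. Caniato, \emph{Topology, Morse index, and area of minimal surfaces in three-manifolds}, arXiv:2609.32001.

\bibitem[ChNa]{ChNa} J. Cheeger, A. Naber, \emph{Quantitative stratification and the regularity of harmonic maps and minimal currents}, Comm. Pure Appl. Math. 66 (2013).

\bibitem[ChTy]{ChTy} S.-Y. Cheng, J. Tysk, \emph{Schr\"odinger operators and index bounds for minimal submanifolds}, Rocky Mountain J. Math. 24 (1994).

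\bibitem[CKM]{CKM} O. Chodosh, D. Ketover, D. Maximo, \emph{Minimal hypersurfaces with bounded index}, Invent. Math. 209 (2017).

\bibitem[CoMi]{CoMi} T. H. Colding, W. P. Minicozzi II, \emph{Uniqueness of blowups and {\L}ojasiewicz inequalities}, Ann. of Math. 182 (2015).

\bibitem[DPM]{DPM} G. De Philippis, F. Maggi, \emph{Sharp stability inequalities for the Plateau problem}, J. Differential Geom. 96 (2014).

\bibitem[DPP]{DPP} G. De Philippis, E. Paolini, \emph{A short proof of the minimality of Simons cone}, Rend. Semin. Mat. Univ. Padova 121 (2009).

\bibitem[Ede]{Ede} N. Edelen, \emph{Degeneration of $7$-dimensional minimal hypersurfaces which are stable or have bounded index}, Arch. Ration. Mech. Anal. 248 (2024); numbering as in arXiv:2103.13563.

\bibitem[HaSp]{HaSp} A. Halavati, L. Spolaor, \emph{On cylindrical singularities of minimal hypersurfaces}, arXiv:2610.10754.

\bibitem[HaSi]{HaSi} R. Hardt, L. Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. 362 (1985).

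\bibitem[Ilm]{Ilm} T. Ilmanen, \emph{A strong maximum principle for singular minimal hypersurfaces}, Calc. Var. Partial Differential Equations 4 (1996).

\bibitem[Liu]{Liu} Z. Liu, \emph{On Simon's area-minimizing hypersurfaces with fractal singular sets}, arXiv:2609.31615.

\bibitem[NaVa]{NaVa} A. Naber, D. Valtorta, \emph{The singular structure and regularity of stationary varifolds}, J. Eur. Math. Soc. 22 (2020).

\bibitem[ScSi]{ScSi} R. Schoen, L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981).

\bibitem[Sim83]{Sim83} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).

\bibitem[Sim87]{Sim87} L. Simon, \emph{A strict maximum principle for area minimizing hypersurfaces}, J. Differential Geom. 26 (1987).

\bibitem[Sim23]{Sim23} L. Simon, \emph{Stable minimal hypersurfaces in $\R^{N+1+\ell}$ with singular set an arbitrary closed $K \subset \{0\} \times \R^\ell$}, Ann. of Math. 197 (2023).

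\bibitem[Song]{Song} A. Song, \emph{Morse index, Betti numbers, and singular set of bounded area minimal hypersurfaces}, Duke Math. J. 172 (2023).

\bibitem[Sze]{Sze} G. Sz\'ekelyhidi, \emph{Minimal hypersurfaces with cylindrical tangent cones}, J. Differential Geom. 133 (2026).

\end{thebibliography}

\end{document}
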